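# Uniqueness of quantization characterizes group manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Quantizing a compact analytic Riemannian manifold $M$ by its adapted Kähler structures produces a field of Hilbert spaces over the upper half plane. Lempert and Szőke showed that the fibers are canonically isomorphic, up to scalars, when this field is analytic and projectively flat. We determine all $M$, and all tubes in phase space, for which this happens. With the half-form correction, the tube must be the whole phase space and $M$ must be locally isometric to a compact Lie group with a biinvariant metric. Without the correction, $M$ must moreover be flat. The corrected classification was known among irreducible symmetric spaces; here no symmetry is assumed. First we show that flatness forces the van Vleck approximation to the heat kernel to be exact. Then we use the differential invariants of the geodesic flow to show that exactness reduces the holonomy group.

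## 1. Introduction

The subject of this paper is the uniqueness problem in geometric quantization. The Hilbert space attached to a mechanical system depends on an auxiliary Kähler structure on its phase space, and one would like to identify the spaces that come from different choices. Following [ADW, Hi], one tries to do this by parallel transport. Lempert and Szőke [LSz2] made the idea rigorous for a compact analytic Riemannian manifold $M$ and its adapted Kähler structures. They obtained a field of Hilbert spaces $H\to S$ over the upper half plane, and a half-form corrected field $H^{\rm corr}\to S$. If such a field is analytic and projectively flat, parallel transport exists and is independent of the path up to scalars. In this sense quantization is unique.

For which $M$ is it unique? In [LSz2] the corrected field is shown to be flat for compact Lie groups with biinvariant metrics. It is not projectively flat for the spheres $S^m$, $m\ne1,3$, nor for bounded tubes over the circle. Simply connected symmetric spaces of rank one are treated in [LSz3]. The strongest result so far is due to Szőke [Sz]: among compact, irreducible, simply connected symmetric spaces, only the group manifolds have a projectively flat corrected field. These proofs rest on representation theory, which reduces the curvature to scalar integrals.

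We answer the question for arbitrary $M$ and tubes of any radius (Theorem 2.2.1). Corrected quantization is unique precisely when the whole phase space is used and $M$ is locally a group manifold. Bare quantization is unique precisely when the whole phase space is used and $M$ is flat. In particular, uniqueness implies that $M$ is locally symmetric.

In Part I we translate the problem into a differential equation on $M\times M$. Hall [Ha] observed that on a compact group the half-form measure is a heat kernel measure. We show that on any $M$, flatness forces the first term of the heat kernel expansion of $-\Delta+\mathrm{Scal}/6$ to solve the heat equation exactly. Group manifolds are known to have this property; see Dowker [Do], whose title asks when such exactness occurs. To produce quantum states we use the determinant of the complexified metric as a weight in $L^2$ estimates, as Song [So] does in his work on Burns' conjecture.

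In Part II we classify the exact manifolds whose adapted complex structure exists on all of $TM$ (Theorem 2.2.2). Exactness is an algebraic relation between the jets of the geodesic flow and the elapsed time. It therefore passes to the Zariski closure of the flow, which is Malgrange's pseudogroup [Ma]; we use its description by differential invariants, cf. [BCD]. Near the identity the relation becomes an equation for hypersurfaces in Euclidean space. Its solutions are Dupin, hence algebraic by a theorem of Cecil, Chi and Jensen [CCJ]. From this we obtain flats in $M$, and then a holonomy invariant function. The Berger–Simons theorem finishes the argument, as it does in the work of Molina and Olmos [MO] on manifolds with closed flats.

Analyticity of the field is part of what uniqueness means here, since a flat field that is merely smooth need not have any parallel transport [LSz2, Example 2.3.4]. We do not decide whether the quantum fields are always analytic. They are analytic for bounded tubes and for normal homogeneous spaces [LSz2, Corollary 10.5.2, Theorem 11.1.1], so in those cases our theorem is a statement about curvature alone.

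# I. Quantization and the heat kernel

## 2. Quantum Hilbert spaces over tubes

**2.1. The fields.** Let $M$ be a compact, connected, orientable, real analytic Riemannian manifold of dimension $m\ge1$. Write $\gamma_v$ for the geodesic with initial velocity $v\in TM$, and put $L(v)=|v|^2$. Let
$$X=\{v\in TM: L(v)<r^2\},\qquad 0<r\le\infty .$$
We assume that the adapted complex structure of [GS, LSz1] exists on a neighborhood of the closure of $X$. If $r=\infty$, one says that $M$ has an *entire tube*. The function $\sqrt L$ is plurisubharmonic, and $L$ is a potential of the Kähler form $\omega$. In particular $X$ is Stein.

For bare quantization let $F\to X$ be the trivial Hermitian line bundle. For corrected quantization let $F$ be any holomorphic square root of $K_X$, with the metric induced by $\omega$. For $y>0$ let $H_y$ be the Hilbert space of holomorphic sections of $F$ with inner product
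$$\langle u,v\rangle_y=c_m\,y^{-m/2}\int_X h^F(u,v)\,e^{-L/y}\,\omega^m .$$
The constant $c_m$ will be fixed in 3.1.

By [LSz2, Theorem 10.5.1], $H_y$ is the fiber of the quantum field at $s\in S$, where $y=\operatorname{Im}s$. In the bare case the inner product has an additional factor $y^{-m/2}$, which changes the curvature only by a scalar. Sections of the field can be viewed as sections over $S\times X$. The connection is Hermitian, and its $(0,1)$ part is $\bar\partial$ in the variable $s$.

**2.2. The results.** Call $M$ *locally a group manifold* if it is locally isometric to a compact Lie group with a biinvariant metric.

**Theorem 2.2.1.** *(i) $H^{\rm corr}\to S$ is a projectively flat analytic Hilbert field if and only if $r=\infty$ and $M$ is locally a group manifold. In that case it is flat.*

*(ii) $H\to S$ is a projectively flat analytic Hilbert field if and only if $r=\infty$ and $M$ is flat.*

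For nearby $x,x'\in M$, let $\sigma(x,x')=\operatorname{dist}(x,x')^2/2$, and let $\theta(x,x')$ be the volume density at $x$ in normal coordinates centered at $x'$. Put
$$P=-\Delta+\mathrm{Scal}/6,\qquad \Delta=\operatorname{div}\operatorname{grad}.$$
Differential operators will act on the first variable. We call $M$ *exact* if
$$P\,\theta^{-1/2}=0\quad\text{near the diagonal.}\tag{2.2.1}$$
Equivalently, $t^{-m/2}e^{-\sigma/2t}\theta^{-1/2}$ is annihilated by $\partial_t+P$.

**Theorem 2.2.2.** *Suppose $M$ has an entire tube. Then $M$ is exact if and only if it is locally a group manifold.*

This will be proved in Part II. In section 3 we deduce Theorem 2.2.1 from it.

**2.3. Entire tubes.** Use a parallel orthonormal frame along $\gamma_v$, and let $Y_0,Y_1$ be the matrix solutions of the Jacobi equation with
$$Y_0(0)=Y_1'(0)=1,\qquad Y_0'(0)=Y_1(0)=0.$$
The matrix $f=Y_0^{-1}Y_1$ is symmetric. With $R_v=R(\cdot,v)v$,
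$$f'=(Y_0^*Y_0)^{-1},\qquad f(t)^{-1}=1/t-tR_v/3+O(t^2).\tag{2.3.1}$$
If $M$ has an entire tube, then by [LSz1] the following holds.

**(H)** *For every $v$, the function $f$ continues holomorphically to the upper half plane, and $\operatorname{Im}f>0$ there.*

A *Herglotz function* will mean a holomorphic function on the upper half plane whose values are symmetric matrices with nonnegative imaginary part.

**Lemma 2.3.1.** *Suppose a Herglotz function $\mu$ is analytic at $0$, real on the real axis near $0$, and $\mu(0)=0$. Then $\mu'(0)\ge0$. If $\mu'(0)a=0$ for a real vector $a$, then $\mu a\equiv0$.*

*Proof.* A nonconstant scalar function with these properties has positive derivative at $0$. Apply this to $a^*\mu a$. If its derivative vanishes, then $a^*(\operatorname{Im}\mu)a=0$, so $(\operatorname{Im}\mu)a=0$. Thus $\mu a$ is real and holomorphic, hence constant. ∎

**Lemma 2.3.2.** *If (H) holds, then $R_v\ge0$, and $\mathfrak n(v)=\ker R_v$ is the space of initial values of parallel Jacobi fields along $\gamma_v$.*

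*Proof.* The function $1/\zeta-f(\zeta)^{-1}$ is Herglotz, because it is obtained from $-f^{-1}$ by removing the atom at $0$ from the Nevanlinna representation. Its derivative at $0$ is $R_v/3$, so $R_v\ge0$, as in [LSz1]. If $R_ve=0$, Lemma 2.3.1 gives $Y_1(t)e=tY_0(t)e$. Thus $Y_0e$ and $tY_0e$ are both Jacobi fields, and so $Y_0'e=0$. The converse is clear. ∎

## 3. Projectively flat fields

**3.1. The weight.** Near $M\subset X$, the volume form extends to a holomorphic $m$-form $\Theta$, and $P$ extends to a holomorphic differential operator. In the corrected case we use the frame $\Theta^{1/2}$ to regard sections as functions. They are defined up to a locally constant sign, which affects none of the formulas.

The conjugation $z\mapsto\bar z$ of $X$ is $v\mapsto-v$. Continue $\sigma$ and $\theta$ holomorphically and evaluate them at $(z,\bar z)$. Then $L=-\sigma/2$, see [GS]. Since
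$$\theta(x,x')^{-1}=\frac{\det(-\partial_x\partial_{x'}\sigma)}{\sqrt{\det g(x)\det g(x')}},$$
the measure $\omega^m$ is a constant multiple of $\theta^{-1}|\Theta|^2$. So near $M$ the integrand of $\langle u,v\rangle_y$ is $u\bar v\,w_y|\Theta|^2$, where
$$w_y=\text{const}\cdot y^{-m/2}e^{-L/y}a .$$
Here $a=\theta^{-1/2}$ in the corrected case and $a=\theta^{-1}$ in the bare case.

The identities $|\nabla\sigma|^2=2\sigma$ and $\Delta\sigma=m+\nabla\sigma\cdot\nabla\log\theta$ give
$$(P-\partial_y)w_y=(q_1/y+q_0)\,w_y,\qquad q_1=-\nabla\sigma\cdot\nabla\log(a\theta^{1/2}),\quad q_0=Pa/a.\tag{3.1.1}$$
In normal coordinates $\theta^{-1/2}=1+\operatorname{Ric}(x,x)/12+\dots$. Hence $q_1$ vanishes to second order on $M$. In the corrected case $q_1\equiv0$ and $q_0|M=0$.

Choose $c_m$ so that $w_y|\Theta|^2$ tends to the volume measure of $M$ as $y\to0$. Write $(\ ,\ )$ for the inner product of $L^2(M)$, and fix a cutoff function $\chi$, equal to $1$ near $M$ and supported in a thin tube.

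**Lemma 3.1.1.** *There is an analytic function $V$ on $M$, zero in the corrected case, such that for $u,v\in H_1$, as $y\to0$,*
$$\langle u,v\rangle_y\to(u,v),\qquad \partial_y\langle u,v\rangle_y\to((P-V)u,v).$$

*Proof.* Inserting $\chi$ in the integrals causes exponentially small errors, and the first limit follows. The operator $P$ is its own transpose with respect to $\Theta$, and its derivatives do not act on $\bar v$. So by (3.1.1), up to such errors,
$$\partial_y\langle u,v\rangle_y=\int\chi\,\bigl(Pu-(q_1/y+q_0)u\bigr)\bar v\,w_y|\Theta|^2 .$$
Let $V$ be the limit of the Gaussian averages of $q_1/y+q_0$ over the fibers of $TM$. ∎

**3.2. The generator.** In this subsection the field is assumed analytic and projectively flat.

**Lemma 3.2.1.** *There are a self-adjoint operator $A$ on $H_1$ and a positive $b\in C^1[0,\infty)$ with the following properties. The space $\mathcal D$ of vectors with compact spectral support is dense in every $H_y$, and*
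$$b(y)\langle u,v\rangle_y=\langle e^{(y-1)A}u,v\rangle_1,\qquad u,v\in\mathcal D.\tag{3.2.1}$$

*Proof.* The scalar curvature form of the field is analytic and invariant under real translations of $S$. Multiplying the inner products by a suitable analytic $b(y)>0$, with $b(1)=1$, therefore produces a flat analytic field, cf. [LSz2, 2.4].

Let $\mathcal V$ be its space of horizontal sections. By [LSz2, Lemmas 4.1.1 and 4.2.1], evaluation at any $s$ is a unitary map from $\mathcal V$ onto the fiber. A horizontal section is a locally uniform limit of smooth sections whose covariant derivatives tend to zero. Hence it is holomorphic on $S\times X$.

Real translations act unitarily on $\mathcal V$. The action is continuous, since evaluations at points of $S\times X$ span a dense set of functionals. By Stone's theorem there is a self-adjoint $A$ with
$$\varphi(s+\alpha)=(e^{i\alpha A/2}\varphi)(s),\qquad\alpha\in\mathbb R .$$
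If $\varphi$ has compact spectral support, this extends to complex $\alpha$ and gives $\varphi(i)=(e^{(y-1)A/2}\varphi)(iy)$. Identifying $\mathcal V$ with $H_1$, we obtain (3.2.1) and the density of $\mathcal D$.

Finally, take $u=v\ne0$ in (3.2.1). Lemma 3.1.1 shows that $b$ extends to $0$ as a positive $C^1$ function. ∎

Put $\beta=b'/b$ and $\ell_y=L/y^2-m/(2y)$. Differentiating (3.2.1) gives
$$\langle Au,v\rangle_y=\partial_y\langle u,v\rangle_y+\beta(y)\langle u,v\rangle_y=\langle(\ell_y+\beta(y))u,v\rangle_y .\tag{3.2.2}$$

**3.3. Existence of sections.** The holomorphic extension of the cometric in the next proof, and the use of its determinant as a weight, are due to Song [So].

**Lemma 3.3.1.** *Let $r=\infty$. There are a neighborhood $U$ of $M$ and a constant $C$ with the following property. Suppose $\psi-L/2$ is continuous and plurisubharmonic, and $\eta$ is a smooth $\bar\partial$-closed $F$-valued $(0,1)$-form supported in $U$. Then $\bar\partial v=\eta$ has a solution with*
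$$\int_X|v|^2e^{-\psi}\omega^m\le C\int_X|\eta|^2e^{-\psi}\omega^m.$$

*Proof.* Regard the columns of $Y_0$ as tangent vectors to the space of geodesics, and let $\xi_j$ be their $(1,0)$ parts. They form a holomorphic frame along the complexified geodesic over the upper half plane [LSz1]. At the point $v\ne0$, which corresponds to the parameter $i$,
$$|\xi_1\wedge\dots\wedge\xi_m|^2=\text{const}/\det\operatorname{Im}f(i),$$
see [LSz2, (11.1.5)].

Consider the real analytic tensor $G=\sum f'_{jk}(i)\,\xi_j\otimes\xi_k$. By (2.3.1), near $M$ it agrees with the holomorphic extension of the cometric. So it is holomorphic on $X$, and $\det G$ is a holomorphic section of $K_X^{-2}$ with norm
$$|\det G|=\text{const}\,|\det f'(i)|/\det\operatorname{Im}f(i).$$
The Schwarz–Pick lemma gives $|a^*f'(i)a|\le a^*\operatorname{Im}f(i)\,a$ for real $a$. Hence $|\det G|$ is bounded above on $X$. It is bounded below on a neighborhood $U$ of $M$.

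Write $F=K_X\otimes K_X^{-j}$, where $j=1$ or $1/2$. Multiply the metric of $K_X^{-j}$ by $|\det G|^{-j}$. The resulting singular metric has nonnegative curvature current. The Hörmander–Demailly estimate for $(m,1)$-forms on a Stein Kähler manifold [De] now gives the required inequality with the extra weight $|\det G|^{-j}$ on both sides. The two bounds on $|\det G|$ remove this weight. ∎

**Lemma 3.3.2.** *Let $r=\infty$.*

*(i) The restrictions of elements of $H_1$ are dense in $L^2(M,F)$.*

*(ii) For $z_0$ near $M$ and small $y$ there are $u_y\in H_{y'}$, with some $y'>y$, such that $\|u_y\|_y=1$ and $\|\ell_yu_y\|_y=O(y^{-2})$. They can be chosen so that their mass outside any fixed neighborhood of $z_0$ is exponentially small in $1/y$.*

*Proof.* (i) Let $u$ be holomorphic near $M$, and let $\chi_0$ be a cutoff equal to $1$ on $\{\sqrt L\le\varepsilon\}$. Solve $\bar\partial v_k=u\,\bar\partial\chi_0$ with $\psi=L/2+k\sqrt L$. Then $\chi_0u-v_k\in H_1$. As $k\to\infty$, the holomorphic sections $v_k$ on $\{\sqrt L<\varepsilon/2\}$ tend to zero in $L^2$, hence uniformly on $M$.

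(ii) In local coordinates choose a holomorphic quadratic polynomial $\phi$ with $L-2\operatorname{Re}\phi\asymp|z-z_0|^2$, and a cutoff $\chi_0$ equal to $1$ near $z_0$. Solve $\bar\partial v=e^{\phi/y}\bar\partial\chi_0$ with $\psi=(1-\varepsilon)L/y$. For small fixed $\varepsilon$ the right side of the estimate is exponentially small, and hence so is $\|(1+L)v\|_y$. Normalize $\chi_0e^{\phi/y}-v$. ∎

**3.4. Proof of Theorem 2.2.1.** Assume that the field is analytic and projectively flat.

Suppose first that $r<\infty$. Then $A$ is bounded, by (3.2.2). Letting $y\to0$ in (3.2.1) gives $(u,u)\ge c\|u\|_1^2$ with $c>0$. But restriction $H_1\to L^2(M,F)$ is compact, and $\dim H_1=\infty$ because $X$ is relatively compact in a larger Stein tube. This contradiction shows that $r=\infty$.

Let $y\to0$ in (3.2.2). By Lemmas 3.1.1 and 3.3.2(i), for $u\in\mathcal D$ we have $Au=(P-V+\beta(0))u$ on $M$, hence near $M$. If $B_y$ denotes the Bergman projection on $H_y$, then (3.2.2) says that
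$$B_y(\ell_yu)=\bigl(P-V+\beta(0)-\beta(y)\bigr)u\quad\text{on }\operatorname{supp}\chi .$$
By density this holds for all $u\in H_{y'}$, $y'>y$.

Take $u=u_y$ from Lemma 3.3.2(ii), pair with $u_y$, and integrate by parts. Since $\partial_yw_y=\ell_yw_y$, formula (3.1.1) gives
$$\int\chi|u_y|^2\bigl(q_1/y+q_0-V+\beta(0)-\beta(y)\bigr)w_y|\Theta|^2=O(e^{-c/y}).$$
In the corrected case $q_1=V=0$, and the limit as $y\to0$ is $q_0(z_0)=0$. The points $(z_0,\bar z_0)$ fill a maximally real submanifold of $X\times X$, so $M$ is exact. By Theorem 2.2.2 it is locally a group manifold.

In the bare case multiply by $y$ before taking the limit. This gives $q_1=0$, so $\theta\equiv1$ and $\operatorname{Ric}=0$. By Lemma 2.3.2, $M$ is flat.

Conversely, let $M$ be locally a group manifold. Its universal cover is $G\times\mathbb R^l$ with $G$ compact, and $X=TM$ is a quotient of $G^{\mathbb C}\times\mathbb C^l$. Thus $P$ and the nowhere vanishing form $\Theta$ are holomorphic on all of $X$, and $a$ is real analytic on $X$.

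Every eigensection $u$ of $P$ on $M$, say $Pu=\lambda u$, extends holomorphically to $X$. Indeed, expand its lift in eigenfunctions on $G$. The coefficients are bounded eigenfunctions of the Laplacian of $\mathbb R^l$, so they are entire, and only finitely many are nonzero.

Consider the corrected case. For a radial function $\psi$ on $\mathbb R^m$, exactness gives
$$P\bigl(\psi(\sqrt L)\,a\bigr)=\tfrac14(\Delta_{\mathbb R^m}\psi)(\sqrt L)\,a,$$
first near $M$ and then, by analyticity of the coefficients, on $X$. Given any holomorphic section $v$, define a smooth radial function $\mu$ on $\mathbb R^m$ by
$$\int_Xu\bar v\,\psi(\sqrt L)\,a\,|\Theta|^2=\int_{\mathbb R^m}\psi\mu$$
for compactly supported radial $\psi$. Integration by parts shows that $\Delta\mu=4\lambda\mu$. So $\mu$ is determined by $\mu(0)=\text{const}\,(u,v)$, and it grows at most exponentially. Taking $v=u$ shows that $u\in H_y$ for all $y$, and then
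$$\langle u,v\rangle_y=e^{y\lambda}(u,v)$$
whenever the integral converges absolutely.

It follows that the eigensections span a dense subspace of each $H_y$. It also follows that the Bergman projection of $e^{\tau L}u$, when this is square integrable, is a multiple of $u$. These are the hypotheses of [LSz2, Lemma 9.1.1], so the field is analytic. Since $\log\|u\|_y^2$ is linear in $y$, the field is flat by [LSz2, Theorem 9.2.1].

If $M$ is flat, then $a\equiv1$ in both cases. The same argument then shows that the bare field is analytic and projectively flat. ∎

# II. Exact manifolds

Until 6.4, $M$ is a compact, simply connected, exact analytic manifold of dimension $m\ge2$ that satisfies (H).

Let $\mathrm{pr}\colon W\to M$ be its unit sphere bundle, $\alpha$ the contact form, $g^T$ the geodesic flow, and $\Xi$ its generator. A local first integral $I$ on $W$ will be extended to $TM\approx T^*M$ as a homogeneous function of degree one. Its Hamiltonian field $\Xi_I$ is tangent to $W$ and commutes with $\Xi$. We write $\nabla I$ and $\operatorname{Hess}I$ for its derivatives along the fibers.

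## 4. The closure of the geodesic flow

**4.1. Exactness in polar coordinates.** Let $\varphi$ be a local diffeomorphism of $W$. Restrict the pull back of the metric by $\mathrm{pr}\circ g^\rho\circ\varphi$ to a fiber sphere, and call the result $\gamma_\rho$. Put $\delta=(\det\gamma_\rho)^{1/4}$ and, where $\delta\ne0$,
$$\Phi(\varphi)=\frac{\mathrm{Scal}\circ\mathrm{pr}\circ\varphi}6+\frac{\partial_\rho^2\delta+\operatorname{div}(\gamma_\rho^{-1}\nabla\delta)}{\delta}\bigg|_{\rho=0}.$$
The determinant, divergence and gradient refer to the round metric.

In geodesic polar coordinates the volume density is $\delta^2$, and $\theta^{-1/2}=T^{(m-1)/2}/\delta$ at radius $T$. So (2.2.1) becomes
$$\Phi(g^T)=\frac{(m-1)(m-3)}{4T^2}\qquad\text{for small }T>0.\tag{4.1.1}$$

**4.2. Admissible vector fields.** To keep track of time we work on $\hat W=W\times\mathbb R$, with last coordinate $t$, and put $Z=\Xi+\partial_t$. Let $n=\dim\hat W$. A *$k$-frame* is the $k$-jet at $0$ of a local diffeomorphism from $\mathbb R^n$ to $\hat W$. Local diffeomorphisms and vector fields on $\hat W$ lift to the frame bundles.

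Let $\mathcal M$ be the field of real meromorphic functions on $W$. Choose $x_1,\dots,x_{n-1}\in\mathcal M$ with generically independent differentials, and put $x_n=t$. The derivatives $x_i^\beta$ of the $x_i$ in a frame are fiber coordinates on the frame bundles. Set
$$\mathcal E_0=\mathcal M(t),\qquad \mathcal E_k=\mathcal E_0(x_i^\beta:1\le|\beta|\le k),\qquad \mathcal E=\bigcup\mathcal E_k .$$
The total derivatives $D_1,\dots,D_n$ act on $\mathcal E$, and so do the changes of variable in $(\mathbb R^n,0)$. Both commute with lifted vector fields.

Let $\mathcal C=\{c\in\mathcal E:Zc=0\}$ and $\mathcal C_k=\mathcal C\cap\mathcal E_k$. A local analytic vector field on $\hat W$ is *admissible* if it annihilates $\mathcal C$.

The components of $\alpha$, $dt$ and $\partial_t$ in a frame belong to $\mathcal C$. So admissible fields preserve these tensors, and are of the form $\Xi_I+bZ$, where $I$ is a local first integral and $b$ is constant. Let $\mathfrak g$ be the sheaf of those $I$ for which $\Xi_I$ is admissible.

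**Lemma 4.2.1.** *Let $a_j,b_j\in\mathcal E$. Suppose the relation $\sum a_j(e)\,b_j(\varphi e)=0$ holds for generic frames $e$ when $\varphi$ is the flow of $Z$ at any small time. Then it also holds for the flow of any admissible $Y$.*

*Proof.* Write $b_j=\sum c_{jl}b'_l$, with $c_{jl}\in\mathcal C$ and the $b'_l$ linearly independent over $\mathcal C$. The assumption gives
$$\sum_l\Bigl(\sum_ja_jc_{jl}\Bigr)Z^kb'_l=0,\qquad k\ge0 .$$
The Wronskian of the $b'_l$ is nonzero, so $\sum_ja_jc_{jl}=0$ for each $l$. Since $Yc_{jl}=0$, it follows that $\sum a_jY^kb_j=0$ for all $k$. ∎

**Lemma 4.2.2.** *$\mathcal C_0\subset\mathcal M$.*

*Proof.* Write $0\ne c\in\mathcal C_0$ as $aP_1/P_2$, with $a\in\mathcal M$ and $P_1,P_2\in\mathcal M[t]$ monic and coprime. As $Z$ lowers the degree of monic polynomials, $Zc=0$ implies $ZP_1=ZP_2=0$. If some $P_i$ had positive degree, its second coefficient would provide $\tau\in\mathcal M$ with $\Xi\tau=1$. This contradicts Poincaré recurrence. ∎

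**Lemma 4.2.3.** *For $k=0,1$ there are finite sets $\mathcal C_k'\subset\mathcal C_k$ such that the following holds for almost every $v\in W$. The elements of $\mathcal C'_k$ restrict to rational functions on the $k$-frames over $\{v\}\times\mathbb R$. Any $t$-independent $k$-jet of a vector field along $\{v\}\times\mathbb R$ that annihilates these elements is the jet of an admissible field.*

*Proof.* For $c\in\mathcal C$ consider the linear differential operator
$$\ell_c(Y)=Yc=\sum_{i,\beta}\frac{\partial c}{\partial x_i^\beta}\,D^\beta Y_i,\qquad Y=\sum Y_i\,\partial/\partial x_i ,$$
whose coefficients are in $\mathcal E$. The $\mathcal E$-span of the $\ell_c$ is stable under changes of variable in $(\mathbb R^n,0)$, and the fixed field of these is $\mathcal E_0$. So the span equals $\mathcal E\otimes\mathcal J$, where $\mathcal J$ is a space of operators with coefficients in $\mathcal E_0$. Since $D_j\circ\ell_c=\ell_{D_jc}$, the space $\mathcal J$ is closed under differentiation. Its analytic solutions are the admissible fields.

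We claim that the elements of $\mathcal J$ of order $\le k$ are combinations of the $\ell_c$ with $c\in\mathcal C_k$. The constants of a differential field are linearly disjoint from any differential subfield, over the constants of that subfield. Hence a transcendence basis $(c_j)$ of $\mathcal C$ over $\mathcal C_k$ is algebraically independent over $\mathcal E_k$. The differentials of the $c_j$ with respect to the variables $x_i^\beta$, $|\beta|>k$, are therefore independent. Every $\ell_c$ is a combination of the $\ell_{c_j}$ and of operators coming from $\mathcal C_k$, and the claim follows. Finitely many elements of $\mathcal C_k$ suffice to span; they form $\mathcal C'_k$.

A reduced Gröbner basis of $\mathcal J$, for the standard ranking by order, is a finite passive orthonomic system. Its coefficients are analytic off a proper analytic subset. By Riquier's theorem [LRSS, Theorem B.2], at such points any choice of parametric derivatives with only finitely many nonzero terms determines an analytic solution. In particular, at generic points every $k$-jet that satisfies the equations of order $\le k$ extends to a solution. ∎

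**4.3. What $\mathfrak g$ inherits from the flow.** Let $I$ be analytic and homogeneous of degree one on an open cone in $\mathbb R^m$. For $|w|=1$ put $Q=\operatorname{Hess}I(w)|w^\perp$. Consider the equation
$$\partial_d^2\delta+\operatorname{div}\bigl((d+Q)^{-2}\nabla\delta\bigr)=\frac{(m-1)(m-3)}{4d^2}\,\delta,\qquad \delta=|\det(d+Q)|^{1/2}.\tag{4.3.1}$$
Here $d$ is a real variable, and div and $\nabla$ act on the unit sphere. After division by $\delta$, both sides are rational in $d$.

Let $W'\subset W$ be the open dense set where $\dim\mathfrak n(w)$ takes its minimum value $c$. For $e\in T_xM$ write $e^h$ and $e^v$ for the horizontal and vertical lifts.

**Lemma 4.3.1.** *Let $I\in\mathfrak g$.*

*(i) The restriction of $I$ to each fiber satisfies (4.3.1).*

*(ii) Over $W'$, the flow of $\Xi_I$ maps the vertical spaces $\mathfrak n^v$ isometrically to one another, and $\mathfrak n\subset\ker\operatorname{Hess}I$.*

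*Proof.* Suppose a meromorphic tensor field is pulled back by $\varphi$ and evaluated on meromorphic vector fields. Writing the vector fields in the frame $e$ and the tensor in the frame $\varphi e$, we get an expression $\sum a_j(e)b_j(\varphi e)$. Such expressions are closed under products and under differentiation along meromorphic vector fields. The elapsed time $T=t(\varphi e)-t(e)$ is one of them.

(i) After multiplication by $T^2$ and by a power of $\det\gamma_0$, equation (4.1.1) is therefore a relation as in Lemma 4.2.1. So it holds for the flow $\varphi^\varepsilon$ of $\Xi_I+d\,Z$, with $T=\varepsilon d$. In normal coordinates at the base point,
$$\mathrm{pr}\,\varphi^\varepsilon(w)=\varepsilon\bigl(\nabla I(w)+d\,w\bigr)+O(\varepsilon^2).$$
Thus $\gamma_0=\varepsilon^2((d+Q)^2+O(\varepsilon))$, analytically in all variables, and $\partial_\rho=\varepsilon^{-1}\partial_d$. Multiply the relation by $\varepsilon^2$ and let $\varepsilon\to0$ to obtain (4.3.1).

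(ii) Let $e$ be a meromorphic section of $\mathfrak n(w)\cap w^\perp$. By Lemma 2.3.2,
$$dg^T(e^v)=T\tilde e^{\,h}+\tilde e^{\,v},\tag{4.3.2}$$
where $\tilde e\in\mathfrak n$ is the parallel translate of $e$. So the horizontal part has squared length $T^2|e|^2$. The vertical part has squared length $|e|^2$ and is null for the nonnegative form defined by the Jacobi operator.

By Lemma 4.2.1 these three relations hold for the flow of $\Xi_I$, with $T=0$. This is the first assertion. Differentiating the vanishing horizontal part in the flow parameter gives $\operatorname{Hess}I\,e=0$. The radial direction is covered by homogeneity. ∎

## 5. The Euclidean equation

In this section $I$ is a solution of (4.3.1) on a cone in $\mathbb R^m$.

**5.1. Curvature spheres.** The eigenvalues of $Q$ have locally constant multiplicities on an open dense set. Work there, and let $\tau$ be an eigenvalue of multiplicity $k$, with eigenbundle $E$ and orthogonal projection $\Pi$ on $E$.

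**Lemma 5.1.1.** *(i) If $m\ne1,3$, then $\det Q\equiv0$.*

*(ii) $\Pi\nabla\tau=0$.*

*(iii) $I$ is an algebraic function.*

*Proof.* (i) Where $\det Q\ne0$, the left side of (4.3.1) is regular at $d=0$.

(ii) The tensor $\nabla Q$ is symmetric, and this gives the claim when $k\ge2$. In general put $\rho=d+\tau$ and write $\delta=\rho^{k/2}h$ for small $\rho>0$, with $h$ analytic and positive. The most singular term in (4.3.1) is
$$\tfrac k2\bigl(\tfrac k2-3\bigr)\,h\,|\Pi\nabla\tau|^2\rho^{k/2-4}.$$
It must vanish, which settles the case $k=1$.

(iii) For large $d$, the hypersurface $\{\nabla I(w)+d\,w\}$ has principal radii $d+\tau$. They have constant multiplicities and, by (ii), are constant along their own principal directions. Thus the hypersurface is proper Dupin. By [CCJ], a connected proper Dupin hypersurface is an open subset of an algebraic hypersurface. So its support function $I+d$ is algebraic. ∎

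**Lemma 5.1.2.** *Suppose $\tau\ne0$. Then $E$ is integrable, and each leaf is open in a round $k$-sphere $\Sigma$. There is a symmetric matrix $B_w$, affine in $w\in\Sigma$, whose eigenvalues along the leaf are the numbers $(\tau'-\tau)^{-1}$. Here $\tau'$ runs over the other eigenvalues of $Q$, with multiplicity.*

*If $k\ge2$, then $\det B$ is constant. If $k=1$, it vanishes at exactly one point of $\Sigma$.*

*Proof.* Put $a=\nabla I-\tau w$. Then
$$da=(Q-\tau)\,dw-w\,d\tau,\qquad w\cdot da+d\tau=0 .$$
The kernel of $da$ is $E$. So $E$ is integrable, and $a$ and $\tau$ are functions of local coordinates $z$ on the space of leaves. A leaf is open in the sphere
$$\Sigma=\{w:|w|=1,\ w\cdot\partial_za+\partial_z\tau=0\}.$$
Its radius $\varrho$ satisfies $\varrho^2=1-|d\tau|^2$, the norm being taken in the metric $|da|^2$. Equivalently,
$$\varrho^{-2}=1+|(Q-\tau)^{-1}\nabla\tau|^2.$$

Define $B_w=-(w\cdot\partial_z^2a+\partial_z^2\tau)$. Differentiating the equations of $\Sigma$ shows that along the leaf
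$$B_w(dz,dz)=dw\cdot da=(Q-\tau)dw\cdot dw .$$
The metric $|da|^2-d\tau^2=|(Q-\tau)dw|^2$ depends on $z$ only. With respect to it, $B_w$ has the stated eigenvalues.

Let $h_0$ be the value of $h$ at $d=-\tau$, so that $h_0^{-2}=|\det B|$. The coefficient of $\rho^{k/2-2}$ in (4.3.1) gives
$$\operatorname{div}(\Pi\nabla h_0)+\frac{k(k-2)}{4\varrho^2}\,h_0=0 .$$
The round measure is the product of the measure on the leaves, the factor $|\det B|$, and a measure in $z$. Hence $\operatorname{div}(\Pi\nabla h_0)=-h_0^2\Delta_\Sigma(h_0^{-1})$, and
$$\Delta_\Sigma|\det B|^{1/2}=\frac{k(k-2)}{4\varrho^2}\,|\det B|^{1/2}.$$
Since $\det B$ is a polynomial, this holds on all of $\Sigma$ where $\det B\ne0$.

Look near a maximum point of $|\det B|$. If $k\ge2$, the maximum principle shows that $\det B$ is constant. If $k=1$ and $\vartheta$ is the angle measured from that point, the equation gives $\det B=\text{const}\cdot\cos^2(\vartheta/2)$. ∎

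**5.2. The focal polynomial.** Suppose now that $\operatorname{Hess}I\ge0$ has constant rank $m-c$, where $2\le c<m$. Locally, the image of $\nabla I$ is a connected submanifold $Y\subset\mathbb R^m$ of codimension $c$. The fiber of $\nabla I$ over $y$ is an open subset of the normal space $N_yY=\ker\operatorname{Hess}I$. We call these fibers *planes*.

The differential of the Gauss map $NY\ni(y,\nu)\mapsto\nu$ sends the horizontal lift of $u\in T_yY$ to $A_\nu u$, where $-A_\nu$ is the shape operator. Its Jacobian
$$J(y,\nu)=\det A_\nu$$
is a homogeneous polynomial of degree $m-c$ in $\nu$. Up to a factor on each plane, $J$ is the conditional density of Lebesgue measure along the planes.

Wherever $J\ne0$, the Gauss map transfers $y\cdot\nu$ to a branch of $I$, whose Hessian is $A_\nu^{-1}$ on $T_yY$. All these branches satisfy (4.3.1), by analytic continuation on the connected unit normal bundle.

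Shrinking $Y$, choose a normal field $\nu_0$ with $A_{\nu_0}>0$. Then $s\mapsto J(y,\nu+s\nu_0)$ has degree $m-c$ and only real roots. In particular $J(y,\cdot)$ has nontrivial real zeros. Let $\|J\|$ be its $L^2$ norm on the unit normal sphere.

**Theorem 5.2.1.** *The function $p=J/\|J\|$ is constant along horizontal curves in $NY$. Thus, as a function on the original cone, its gradient is tangent to the planes. It is not constant on any open subset of the unit sphere.*

*Proof.* The last statement holds because $J(y,\cdot)$ has nontrivial real zeros.

Consider a generic point of the hypersurface $\mathcal Z=\{J=0\}\subset NY$, with local defining function $\phi$. Let $j$ be the corank of $A_\nu$ along $\mathcal Z$ near this point. The Schur complement of the invertible block of $A_\nu$ is $\phi$ times a $j\times j$ matrix. This matrix is definite, since $A_{\nu_0}>0$. Consequently $J$ is $\phi^j$ times a unit, and the $j$ small eigenvalues of $A_\nu$ are comparable to $\phi$ and all have the same sign.

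We claim that horizontal vectors are tangent to $\mathcal Z$. Suppose not, and work in the unit normal bundle. Near a generic point of $\mathcal Z$, on the side $\phi>0$, the multiplicities of $A_\nu$ are constant. The eigenprojections extend continuously to $\mathcal Z$ there, being bounded subanalytic maps. Some eigenspace component of the horizontal gradient of $\phi$ is nonzero at our point. Following it, we get a horizontal curve, tangent to an eigenbundle, that reaches $\mathcal Z$ transversally.

The Gauss map takes this curve into a leaf as in Lemma 5.1.2, with a constant eigenvalue $\tau\ne0$. If $\kappa$ is a small eigenvalue of $A_\nu$, the corresponding eigenvalue of $B$ is $\kappa/(1-\tau\kappa)$. So along the curve, $j$ eigenvalues of $B$ tend to zero. They have the same sign and are comparable to the remaining length of the curve. The other eigenvalues of $B$ stay away from zero, since the corresponding $\tau'$ are bounded.

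This is impossible if $k\ge2$, because $\det B$ is then constant. If $k=1$, the vanishing eigenvalues have analytic branches on the circle $\Sigma$ with simple zeros, and all of them cross zero in the same direction. So the index of $B$ changes at that point. But $B$ is invertible on the rest of the circle, which is connected. This contradiction proves the claim.

Let $u$ be the horizontal lift of a vector field on $Y$. By the claim, $uJ/J$ is regular at generic points of $\mathcal Z$. On a generic line $\nu+s\nu_0$ it is therefore a rational function with no poles and bounded at infinity. So it equals its limit at infinity, which is its value at $\nu_0$. Thus $uJ/J$ is independent of $\nu$. It then equals $u\|J\|/\|J\|$, and $up=0$. ∎

## 6. Flats and holonomy

**6.1. Commutativity.**

**Lemma 6.1.1.** *If $I,I'\in\mathfrak g$, then $\Xi_{I'}I=0$.*

*Proof.* By Lemmas 4.3.1 and 5.1.1, $I$ is algebraic on each fiber over a small ball $B\subset M$. The existence of a polynomial relation of given degree is an analytic condition on the base point, so by Baire's theorem the degree can be taken uniform. Hence $I$ is algebraic over the field of functions that are meromorphic on $B$ and rational on the fibers.

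The geodesic spray is a derivation of this field and annihilates $I$. So the coefficients of the monic minimal polynomial of $I$ are first integrals, and they are homogeneous on the fibers.

Each such coefficient $R$ extends to all of $TM$. To see this, let $B'\supset B$ be a concentric convex ball, whose radius is fixed independently of $B$. Let $\Omega\subset TB'$ consist of the nonzero vectors whose forward geodesic meets $B$ before leaving $B'$. This set is connected and has connected nonempty fibers. The flow extends $R$ to a meromorphic function on $\Omega$.

Rationality of bounded degree on the fibers means that finitely many functions $\xi^\beta$, $\xi^\beta R$ of the fiber variable $\xi$ are linearly dependent. This is expressed by the vanishing of minors formed from their fiber derivatives. It therefore persists on $\Omega$, and $R$ extends to $TB'$, rationally on the fibers. Since $M$ is simply connected, the monodromy theorem gives a global extension.

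Thus $I$ is algebraic over $\mathcal C_0$, which $\Xi_{I'}$ annihilates. ∎

We now fix a generic $v\in W'$. Near $v$ the functions in $\mathcal C'_0$ are analytic and have constant rank, and we call their level sets in $W$ *leaves*. By Lemmas 4.2.2 and 4.2.3, the tangent spaces of the leaves are spanned by finitely many fields $\Xi_{I_j}$, with $I_j\in\mathfrak g$. By Lemma 6.1.1, $d\alpha$ vanishes on the leaves.

Identify $\ker\alpha\subset T_vW$ with the symplectic space $V$ of normal Jacobi fields along $\gamma_v$. The tangent space of the leaf at $v$ is $\mathbb R\Xi\oplus V_0$, where $V_0\subset V$ is isotropic. The times at which some nonzero member of an isotropic space of Jacobi fields vanishes are isolated. So for generic $v$, no nonzero element of $V_0$ vanishes at time $0$.

By Birkhoff's theorem we may also assume that the orbit of $v$ returns to each neighborhood of $v$ for a set of times of positive density.

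**6.2. The mean twist.**

**Lemma 6.2.1.** *There is an $I\in\mathfrak g$ near $v$ such that $\operatorname{Hess}I\ge0$ and $\ker\operatorname{Hess}I=\mathfrak n$.*

*Proof.* Suppose $g^Tv$ is close to $v$. Then it lies in the leaf of $v$, so $g^Tv=\psi(v)$, where $\psi$ is the time one map of a small constant combination of the $\Xi_{I_j}$. Write the derivative of $\psi^{-1}g^T$ on $V$ as $1+N_T$.

This map preserves the differentials of the functions in $\mathcal C'_0$, so $N_TV\subset V_0$. It is symplectic, so $N_T$ vanishes on the symplectic complement $V_0^\perp\supset V_0$. In particular $N_T^2=0$.

On the $1$-frames over $\{v\}\times\mathbb R$, the functions in $\mathcal C_1'$ are invariant under $1+N_T$ combined with $t\mapsto t+T$. They are rational and invariant under all iterates of this map. Hence they are invariant under $1+bN_T$ combined with $t\mapsto t+bT$, for every real $b$. Thus

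$$\text{the 1-jet with value }\partial_t\text{ and linear part }N_T/T\text{ annihilates }\mathcal C_1'.\tag{6.2.1}$$

Next we compute a limit of $N_T/T$. Let the columns of $\mathbf J(t)$ be a basis of $V_0$, and put $\mathbf J_0=\mathbf J(0)$ and $\Gamma=\mathbf J_0^*\mathbf J_0>0$. Use this basis on $V_0$ and the dual basis on $V/V_0^\perp$, so that a field $\eta$ with $\eta(0)=0$ has coordinates $\mathbf J_0^*\eta'(0)$. Then $N_T\colon V/V_0^\perp\to V_0$ is a square matrix. (If $V_0=0$, these matrices are empty and $N_T=0$.)

Let $\Lambda(t)\subset V$ consist of the fields vanishing at $t$. If a Lagrangian $\Lambda$ is transversal to $\Lambda(0)$, each $\xi\in V_0$ is congruent modulo $\Lambda$ to a unique $\eta\in\Lambda(0)$. Put $\mathcal N(\Lambda)\xi=[\eta]\in V/V_0^\perp$. For $\Lambda=\Lambda(t)$ this gives
$$\mathcal N(t)=\mathbf J_0^*Y_1(t)^{-1}\mathbf J(t)=\mathbf J_0^*f(t)^{-1}\mathbf J_0+\mathbf J_0^*\mathbf J'(0).\tag{6.2.2}$$
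The last term is symmetric, because $V_0$ is isotropic. By (H), $\mu=\mathcal N^{-1}$ is a Herglotz function, with $\mu(0)=0$ and $\mu'(0)=\Gamma^{-1}$. Its Nevanlinna representation gives
$$\mu(\zeta)=\zeta N+\tilde\mu(\zeta),$$
where $N\ge0$ is constant, $\tilde\mu$ is Herglotz, and $\tilde\mu(i\lambda)=o(\lambda)$ as $\lambda\to\infty$.

Fix a small $s>0$. We have $\Lambda(T+s)=(1-N_T)\Lambda'$, where $\Lambda'$ is the pull back of the vertical space by $g^s\psi$. If $g^Tv$ lies in a sufficiently small fixed neighborhood of $v$, then $\Lambda'$ is close to $\Lambda(s)$. For such $T$, outside a discrete set,
$$\mu(T+s)=N_T+\mathcal N(\Lambda')^{-1}=N_T+O(1).$$

The boundary values of $\tilde\mu(\lambda\zeta)/\lambda$ tend to zero locally in measure as $\lambda\to\infty$. Indeed, for real $a$ the holomorphic function $(1-ia^*\tilde\mu(\lambda\zeta)a/\lambda)^{-1}$ is bounded by $1$ and tends to $1$ at $\zeta=i$. Since the return times have positive density, $N_T/T\to N$ along some sequence of them.

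By (6.2.1) and Lemma 4.2.3, there is an admissible field with value $\partial_t$ and linear part $N$ at $v$. Write it as $Z-\Xi_I$. On the fiber through $v$, its projection to $M$ is $w-\nabla I(w)$. Differentiating in $w$, we find that on $v^\perp$
$$\operatorname{Hess}I(v)=1-\mathbf J_0N\mathbf J_0^* .$$
Lemma 2.3.1 gives $\tilde\mu'(0)=\Gamma^{-1}-N\ge0$. Hence $\operatorname{Hess}I(v)\ge0$.

Suppose $e\perp v$ is in its kernel. Put $a=\mathbf J_0^*e$ and $a'=Na$. Then $e=\mathbf J_0a'$ and $a=\Gamma a'$, so $\tilde\mu'(0)a=0$. By Lemma 2.3.1, $\mu(t)a=ta'$, that is, $\mathcal N(t)a'=a/t$. The coefficient of $t$ in (6.2.2) now gives $\langle R_ve,e\rangle=0$, so $e\in\mathfrak n(v)$.

The inclusion $\mathfrak n\subset\ker\operatorname{Hess}I$ holds near $v$ by Lemma 4.3.1(ii). As $\dim\mathfrak n$ is constant there, both assertions of the lemma extend from $v$ to a neighborhood. ∎

**6.3. A holonomy invariant function.**

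**Theorem 6.3.1.** *If $m\ne3$, the holonomy group of $M$ is not transitive on the unit sphere.*

*Proof.* Take $I$ from Lemma 6.2.1. By Lemma 5.1.1(i) we have $c\ge2$. Also $c<m$, since a compact simply connected manifold is not flat. Applying Theorem 5.2.1 in each fiber, we get a homogeneous analytic function $p$ near $v$ in $TM$, whose vertical gradient satisfies
$$\nabla^vp\in\mathfrak n.\tag{6.3.1}$$

By Lemma 4.3.1(ii) and homogeneity, the flow of each $\Xi_{I_j}$ maps planes to planes by linear isometries. It preserves Liouville measure, so it preserves the conditional density $J$ up to a positive factor on each plane. Hence it preserves $p$. Thus $p$ is constant on the leaves of 6.1.

If $e\in\mathfrak n(w)$, then $e^h$ is tangent to the leaf through $w$. This is clear for $e=w$. Let $e\perp w$ and $R\in\mathcal C'_0$. The number $dR(\tilde e^{\,h})$ is constant along the orbit, and by (4.3.2) so is $T\,dR(\tilde e^{\,h})+dR(\tilde e^{\,v})$. For recurrent $w$ this forces $dR(e^h)=0$, and recurrent points are dense. Consequently $p$ is a first integral, and its horizontal gradient satisfies
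$$\nabla^hp\perp\mathfrak n.\tag{6.3.2}$$

Because $p$ is a first integral, $\nabla^vp$ is a Jacobi field along each geodesic, with covariant derivative $-\nabla^hp$. By Lemma 2.3.2, $\mathfrak n$ is parallel along the geodesic. So (6.3.1) implies $\nabla^hp\in\mathfrak n$. Together with (6.3.2), this gives $\nabla^hp=0$.

All iterated brackets of horizontal vector fields therefore annihilate $p$. These include the vertical fields defined by the curvature operators and their covariant derivatives, which span the holonomy algebra of an analytic manifold [KN, II.10 and III.9]. So $p$ is locally constant on holonomy orbits. It is not locally constant on the unit sphere, by Theorem 5.2.1. ∎

**6.4. Proof of Theorem 2.2.2.** First let $M$ be a compact, simply connected symmetric space, with maximal flat $\mathfrak a$ and restricted root multiplicities $m_\lambda$. On $\mathfrak a$ we have $\theta^{-1/2}=\varpi/\delta$, where
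$$\varpi=\prod_{\lambda>0}\lambda^{m_\lambda/2},\qquad \delta=\prod_{\lambda>0}(\sin\lambda)^{m_\lambda/2}.$$
The formula for the radial part of the Laplacian gives
$$\theta^{1/2}\Delta\theta^{-1/2}=\frac{\Delta_{\mathfrak a}\varpi}{\varpi}-\frac{\Delta_{\mathfrak a}\delta}{\delta}.\tag{6.4.1}$$
The value at $0$ is $\mathrm{Scal}/6$. So exactness means that this meromorphic function is constant.

For a group manifold all $m_\lambda$ equal $2$. Weyl's denominator formula shows that $\delta$ is an eigenfunction of $\Delta_{\mathfrak a}$, and then its lowest homogeneous term $\varpi$ is harmonic. So (6.4.1) is constant. Exactness is local and is unaffected by Euclidean factors, and the "if" part of the theorem follows.

Suppose conversely that (6.4.1) is constant. Let $\delta^2$ vanish to order $k$ along an affine hyperplane not containing $0$. Then (6.4.1) has a double pole there, unless $k(k-2)=0$. For an indivisible root $\lambda$, the hyperplanes $\lambda=\pi/2$ and $\lambda=\pi$ give
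$$m_{2\lambda}\in\{0,2\},\qquad m_\lambda+m_{2\lambda}=2.$$
Hence the root system is reduced and all multiplicities are $2$. This characterizes group manifolds among compact simply connected symmetric spaces [Lo, Theorem 4.4, p. 82]. The same characterization is used in [Sz].

Now let $M$ be any exact manifold with an entire tube. Its curvature is nonnegative. By [CG] and de Rham's theorem, its universal cover is a product of a Euclidean space and compact, simply connected, irreducible manifolds. Each factor satisfies (H). Each factor is also exact, because $\theta^{1/2}P\theta^{-1/2}$ is additive under products and always vanishes on the diagonal. So it suffices to treat one irreducible factor, which we again call $M$.

If $m\ne3$, its holonomy group is irreducible and, by Theorem 6.3.1, not transitive on the sphere. By the Berger–Simons theorem [Si], $M$ is symmetric. By what we have just shown, it is a group manifold.

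Finally let $m=3$. Exactness says that the first correction in the heat kernel expansion of $P$ vanishes near the diagonal. By the transport equations, so does the second. The integral of the second coefficient over the diagonal is
$$\frac1{180}\int_M\bigl(|\mathrm{Rm}|^2-|\mathrm{Ric}|^2\bigr)=\frac1{180}\int_M\bigl(3|\mathrm{Ric}|^2-\mathrm{Scal}^2\bigr),$$
see [Gi]; the equality uses $m=3$. The last integrand is nonnegative and vanishes only where the metric is Einstein. So $M$ has constant curvature and is the round sphere $S^3=\mathrm{SU}(2)$. ∎

## References

[ADW] S. Axelrod, S. Della Pietra, E. Witten, Geometric quantization of Chern–Simons gauge theory, J. Differential Geom. 33 (1991).

[BCD] D. Blázquez-Sanz, G. Casale, J. S. Díaz Arboleda, Malgrange–Galois groupoid of Painlevé VI equation with parameters, arXiv:2005.10291.

[CCJ] T. Cecil, Q.-S. Chi, G. Jensen, On Kuiper's question whether taut submanifolds are algebraic, Pacific J. Math. 234 (2008); arXiv:math/0512089.

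[CG] J. Cheeger, D. Gromoll, The splitting theorem for manifolds of nonnegative Ricci curvature, J. Differential Geom. 6 (1971).

[De] J.-P. Demailly, Estimations $L^2$ pour l'opérateur $\bar\partial$ d'un fibré vectoriel holomorphe semi-positif au-dessus d'une variété kählérienne complète, Ann. Sci. École Norm. Sup. 15 (1982).

[Do] J. S. Dowker, When is the "sum over classical paths" exact?, J. Phys. A 3 (1970).

[Gi] P. Gilkey, The spectral geometry of a Riemannian manifold, J. Differential Geom. 10 (1975).

[GS] V. Guillemin, M. Stenzel, Grauert tubes and the homogeneous Monge–Ampère equation, J. Differential Geom. 34 (1991).

[Ha] B. Hall, Geometric quantization and the generalized Segal–Bargmann transform for Lie groups of compact type, Comm. Math. Phys. 226 (2002).

[Hi] N. Hitchin, Flat connections and geometric quantization, Comm. Math. Phys. 131 (1990).

[KN] S. Kobayashi, K. Nomizu, Foundations of Differential Geometry I, Interscience, 1963.

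[Lo] O. Loos, Symmetric Spaces II, Benjamin, 1969.

[LRSS] M. Lange-Hegermann, D. Robertz, W. Seiler, M. Seiss, Singularities of algebraic differential equations, arXiv:2002.11597.

[LSz1] L. Lempert, R. Szőke, Global solutions of the homogeneous complex Monge–Ampère equation and complex structures on the tangent bundle of Riemannian manifolds, Math. Ann. 290 (1991).

[LSz2] L. Lempert, R. Szőke, Direct images, fields of Hilbert spaces, and geometric quantization, Comm. Math. Phys. 327 (2014); arXiv:1004.4863.

[LSz3] L. Lempert, R. Szőke, Curvature of fields of quantum Hilbert spaces, Q. J. Math. 66 (2015); arXiv:1204.0963.

[Ma] B. Malgrange, Le groupoïde de Galois d'un feuilletage, Monogr. Enseign. Math. 38 (2001).

[MO] B. Molina, C. Olmos, Manifolds all of whose flats are closed, J. Differential Geom. 45 (1997).

[Si] J. Simons, On the transitivity of holonomy systems, Ann. of Math. 76 (1962).

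[So] K. Song, Revised Demailly's affineness criterion and algebraization of entire Grauert tubes, arXiv:2605.05582.

[Sz] R. Szőke, Quantization of compact Riemannian symmetric spaces, J. Geom. Phys. 119 (2017); arXiv:1609.03794.
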